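\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\loc}{{\rm loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Very weak solutions of the porous medium equation]
{The sharp regularity threshold for sign-changing very weak solutions of the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

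\begin{abstract}
By a theorem of Dahlberg and Kenig, nonnegative distributional solutions of
$$\pa_t u=\Delta(|u|^{m-1}u),\qquad m>1,$$
are locally H\"older continuous. This is shown to be false for solutions that change sign, and the
integrability that restores it is determined. There is an explicit exponent $q_m\in(m,m+1)$, the same in
all dimensions, such that solutions in $L^q_{\loc}$ are H\"older continuous if $q>q_m$, whereas unbounded
solutions with compact support in space and time exist in $L^q$ if $q<q_m$. The same exponent governs
uniqueness for the periodic Cauchy problem and Calder\'on-Zygmund estimates below the natural exponent.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the interior regularity of {\it very weak solutions} to the porous medium
equation
\begin{equation}\label{pme}
\pa_t u=\Delta\beta(u),\qquad \beta(s):=|s|^{m-1}s,\quad m>1,
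\end{equation}
in an open set $\OO\subset\RR^n\times\RR$, $n\geq1$. No sign condition is imposed on $u$.

\begin{definition}
A very weak solution of \eqref{pme} is a function $u\in L^m_{\loc}(\OO)$ such that
$$\int_{\OO}\big(u\,\pa_t\varphi+\beta(u)\Delta\varphi\big)\,dx\,dt=0
\quad\text{for all }\varphi\in C_0^\infty(\OO).$$
\end{definition}

Dahlberg and Kenig \cite{DK} proved that every {\it nonnegative} very weak solution is locally H\"older
continuous; see also \cite{DaK}. For solutions of either sign, the energy method gives the same conclusion
if $u\in L^{m+1}_{\loc}$ (the argument is recalled in Section \ref{sec5}). Thus $m+1$ is the natural exponent
for \eqref{pme}. Our goal is to decide whether the sign condition can be dropped from the
Dahlberg--Kenig theorem and, if not, how far below $m+1$ regularity persists. To the best of our knowledge
both questions have remained open.

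The answer involves the function
\begin{equation}\label{Xi}
\Xi(q):=\Big(\frac{q}{m+1-q}\Big)^{m+1}\Big(\frac{q-m}{q-1}\Big)^{m-1},\qquad m<q<m+1,
\end{equation}
which increases strictly from $0$ to $\infty$. We define $q_m\in(m,m+1)$ by
$$\Xi(q_m)=1.$$
For example, $q_2\approx2.09$ and $q_3=2+2/\sqrt3$. Our two main results are as follows.

\begin{theorem}\label{main}
Let $n\geq1$, $m>1$ and $q>q_m$. Every very weak solution $u\in L^q_{\loc}(\OO)$ of \eqref{pme} has a locally
H\"older continuous representative, and $\nabla\beta(u)\in L^2_{\loc}(\OO)$.
\end{theorem}

\begin{theorem}\label{counter}
Let $n\geq1$, $m>1$ and $m\leq q<q_m$, and let $\OO\subset\RR^{n+1}$ be a nonempty bounded open set. There is a
very weak solution $u\in L^q(\RR^{n+1})$ of \eqref{pme} in $\RR^{n+1}$ that vanishes a.e. outside $\OO$ and
belongs to no $L^p(\RR^{n+1})$ with $p>q_m$. In particular, $u$ is not essentially bounded.
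\end{theorem}

Theorem \ref{main} rests on estimates below the natural exponent. The first of them is stated for the
potential $\phi$, which is defined by $\Delta\phi=u$ and $\pa_t\phi=\beta(u)$ and which solves the dual
porous medium equation studied in \cite{BHV}.

\begin{theorem}\label{CZ}
Let $q_m<q<m+1$.

{\rm (i)} If $\phi\in L^1(\RR^{n+1})$ has compact support, $\Delta\phi\in L^q$ and $\pa_t\phi\in L^{q/m}$, then
$$\int\big(|\Delta\phi|^q+|\pa_t\phi|^{q/m}\big)\,dx\,dt\leq C(m,q)\int|\pa_t\phi-\beta(\Delta\phi)|^{q/m}\,dx\,dt.$$

{\rm (ii)} Let $q\leq r\leq m+1$ and $f\in L^{r/m}_{\loc}(\OO)$. If $u\in L^q_{\loc}(\OO)$ satisfies
$\pa_tu=\Delta(\beta(u)+f)$ in the sense of distributions, then $u\in L^r_{\loc}(\OO)$.
\end{theorem}

Uniqueness of distributional solutions is classical for bounded solutions \cite{BC} and for nonnegative
ones \cite{Pie}; see \cite{Vaz} for the general theory. With neither assumption we obtain the next
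statement, in which the initial datum is attained in the sense of distributions.

\begin{corollary}\label{unique}
Let $u_0\in L^{m+1}(\TT^n)$. If $q>q_m$, then \eqref{pme} has at most one very weak solution in
$L^q(\TT^n\times(0,T))$ with initial datum $u_0$. If $m\leq q<q_m$, this fails for $u_0=0$.
\end{corollary}

\begin{remark}{\rm
We do not decide the borderline case $q=q_m$, and we do not treat fast diffusion, $m<1$.
}\end{remark}

The corresponding questions for the $p$-Laplacian have a long history. Iwaniec and Sbordone \cite{IS} and Lewis
\cite{Lew} showed that very weak solutions in $W^{1,p-\delta}$ have finite energy when $\delta$ is small; see
\cite{SS} for recent work. Kinnunen and Lewis \cite{KL} did the same for the parabolic equation. Colombo and
Tione \cite{CT} disproved the conjecture that the minimal integrability suffices. When $n=1$, the function
$\pa_x\phi$ solves the parabolic $p$-Laplace equation with $p=m+1$, so that the method of \cite{KL} yields
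regularity for $q>m+1-\delta$ with an unspecified $\delta$. For $n\geq2$ there is no such link, and we know of
no earlier regularity result for sign-changing solutions of \eqref{pme} below $m+1$.

Our starting point is the scheme used by Adimurthi and Phuc \cite{AP}, after \cite{Lew}, for elliptic equations
in rough domains. One truncates the solution at a level $\lambda$, derives an energy inequality for the
truncation, and integrates it against $\lambda^{-1-\delta}d\lambda$. One then compares with an auxiliary solution
below the natural exponent. In \cite{AP} the truncation is a Lipschitz extension from a sublevel set of a maximal
function, and the constants lost in that step force $\delta$ to be small.

Two new ingredients allow us to reach every $\delta<m+1-q_m$. First, we truncate the potential by taking its
largest minorant $v$ with $\Delta v\geq-a$ and $\pa_tv\leq b$. This loses no constant (Lemma \ref{level}). The
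resulting inequality can be integrated in $\lambda$ only if $(\Delta\phi,\pa_t\phi)$ avoids one quadrant of the
plane. Second, we show that every potential is a difference of two that avoid this quadrant, the first being
a supersolution controlled by the data (Proposition \ref{twosided}).

The envelope is a relative of the one in the parabolic Aleksandrov--Bakelman--Pucci principle \cite{Tso}, and
Lemma \ref{level} is akin to \v{S}ver\'ak's inequality for the determinant of a Hessian \cite{Sve}. Building a sharp
function by integrating simple ones is also familiar from Burkholder's method \cite{Ose}. The proof of
Theorem \ref{counter} uses staircase laminates, which go back to Faraco \cite{Far}. The particular staircase is the
one introduced for the $p$-Laplacian in \cite{CT} (see also \cite{KMSX}); we transplant it to the pair
$(\Delta\phi,\pa_t\phi)$.

\bigskip

\noindent{\bf Notation.} We put $s^\pm=\max\{\pm s,0\}$ and $D\phi=(\Delta\phi,\pa_t\phi)$. For $X=(u,w)\in\RR^2$
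and $\rho>0$ we set
$$R(X)=|u|+|w|^{1/m},\qquad E(X)=|w-\beta(u)|^{1/m},\qquad \rho\circ X=(\rho u,\rho^mw).$$
The functions $R$ and $E$ are even, and homogeneous of degree one under $X\mapsto\rho\circ X$. The set $\{E=0\}$ is
the graph of $\beta$. Since $s\mapsto s^{1/m}$ is subadditive,
\begin{equation}\label{elem1}
E(X)\leq R(X)\leq2|u|+E(X),\qquad R(X+Y)\leq R(X)+R(Y).
\end{equation}
Together with Young's inequality, subadditivity also gives, for every $\theta>0$,
\begin{equation}\label{elem2}
E(X+Y)\leq E(X)+\theta R(X)+C(m,\theta)R(Y).
\end{equation}
We shall also use the elementary bound
\begin{equation}\label{elem3}
|s-s'|\leq2\,|\beta(s)-\beta(s')|^{1/m},\qquad s,s'\in\RR.
\end{equation}

\section{Truncation estimates}\label{sec2}

We first work on a finite grid, where no question of regularity arises. Fix $h>0$ and an integer $J\geq3$. Let
$V=(h\ZZ/Jh\ZZ)^n$ and
$$\Delta_hg(x)=h^{-2}\sum_{i=1}^n\big[g(x+he_i)+g(x-he_i)-2g(x)\big],\qquad x\in V.$$
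A {\it grid function} is a sequence $z=(z^k)_{k=0}^J$ of real functions on $V$ with $z^0=0$. We write
$$D_hz^k=\big(\Delta_hz^k,\ (z^k-z^{k-1})/h\big),\qquad1\leq k\leq J.$$
A sum $\sum$ without indices runs over $x\in V$ and $1\leq k\leq J$.

\begin{lemma}\label{trunc}
Let $a,b>0$, and let $z$ be a grid function with $D_hz=(u,w)$. There is a grid function $v\leq z$ such that
$D_hv=(U,W)$ satisfies
\begin{equation}\label{pointtrunc}
(U+a)(b-W)\leq(u+a)^+(b-w)^+
\end{equation}
at every point of the grid.
\end{lemma}

\begin{proof}
Put $v^0=0$. Given $v^{k-1}\leq z^{k-1}$, let $v^k$ be the pointwise supremum of all $g:V\to\RR$ with
$$g\leq z^k,\qquad g\leq v^{k-1}+hb,\qquad\Delta_hg\geq-a.$$
Large negative constants are admissible. The third condition bounds $g(x)$ by an increasing function of the
values of $g$ at the neighbors of $x$. Hence $v^k$ is itself admissible, so $U\geq-a$ and $W\leq b$.

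Suppose that $v^k(x)<z^k(x)$. If $U>-a$ and $W<b$ at this point, we can increase $v^k(x)$ slightly and keep all
three conditions, which contradicts maximality. So the left side of \eqref{pointtrunc} vanishes.

Suppose that $v^k(x)=z^k(x)$. Since $v^k\leq z^k$ and $v^{k-1}\leq z^{k-1}$ on $V$, we have $U\leq u$ and $W\geq w$
at this point. Thus $0\leq U+a\leq u+a$ and $0\leq b-W\leq b-w$, and \eqref{pointtrunc} follows.
\end{proof}

The next lemma is the energy inequality for the truncation.

\begin{lemma}\label{level}
For all $a,b>0$ and every grid function $z$ with $D_hz=(u,w)$ there holds
$$\sum\big[(u+a)^+(b-w)^+-ab-bu+aw\big]\geq0.$$
\end{lemma}

\begin{proof}
Take $v$ from Lemma \ref{trunc}. Summation by parts gives $\sum U=0=\sum u$, and
$$h\sum W=\sum_{x\in V}v^J(x)\leq\sum_{x\in V}z^J(x)=h\sum w.$$
The form $\langle g,g'\rangle=-\sum_{x\in V}g'(x)\Delta_hg(x)$ is symmetric and nonnegative, so
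$$-h\sum UW=\sum_{k=1}^J\langle v^k,v^k-v^{k-1}\rangle
\geq\frac12\sum_{k=1}^J\big(\langle v^k,v^k\rangle-\langle v^{k-1},v^{k-1}\rangle\big)\geq0.$$
Consequently,
$$\sum(U+a)(b-W)=\sum(ab+bU-aW-UW)\geq\sum(ab+bu-aw).$$
It remains to use \eqref{pointtrunc}.
\end{proof}

We now choose $a=\kappa\lambda$ and $b=\lambda^m$, where $\kappa>0$ will be fixed later, and integrate in
$\lambda$. For $X=(u,w)$ let
$$F_\lambda(X)=(u+\kappa\lambda)^+(\lambda^m-w)^+-\kappa\lambda^{m+1}-\lambda^mu+\kappa\lambda w,$$
$$\ell(X)=\max\{u^-/\kappa,\ (w^+)^{1/m}\},\qquad H(s,X)=\kappa w-ms^{m-1}u-(m+1)\kappa s^m.$$
The function $F_\lambda(X)$ is continuous in $\lambda>0$. It equals $\kappa\lambda w-\lambda^mu-\kappa\lambda^{m+1}$
for $\lambda<\ell(X)$, and $-uw$ for $\lambda>\ell(X)$. Consider the set
$$\SSS=\{(u,w):\ u\leq0\ \text{ or }\ w\geq0\}.$$
If $X\in\SSS$ and $\ell(X)=0$, then $uw=0$. It follows that
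\begin{equation}\label{FH}
F_\lambda(X)=\int_0^{\min\{\lambda,\ell(X)\}}H(s,X)\,ds\qquad\text{for all }X\in\SSS,\ \lambda>0.
\end{equation}

To gain integrability we need truncated powers as well as powers. For $\bar q\in(m,m+1]$ and
$0<\ep<\bar q-m$, let $\NN(\bar q,\ep)$ be the class of functions
\begin{equation}\label{Nclass}
N(s)=s^q\min\{s,L\}^{r-q},\qquad s\geq0,
\end{equation}
with $L>0$, $q<m+1$ and $\bar q-\ep\leq q\leq r\leq\min\{\bar q+\ep,m+1\}$. Such functions satisfy
\begin{equation}\label{Nprop}
\min\{\theta^q,\theta^r\}N(s)\leq N(\theta s)\leq\max\{\theta^q,\theta^r\}N(s),\qquad\theta>0.
\end{equation}
In particular, $N(s+s')\leq2^{m+1}(N(s)+N(s'))$. We define
$$G_N(X)=\int_0^{\ell(X)}H(s,X)\,N(s)\,s^{-m-1}\,ds,$$
which converges absolutely because $q>m$.

\begin{lemma}\label{integrated}
Let $N\in\NN(\bar q,\ep)$, and let $z$ be a grid function such that $D_hz\in\SSS$ everywhere. Then
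$\sum G_N(D_hz)\geq0$.
\end{lemma}

\begin{proof}
The function $N(s)s^{-m-1}$ is continuous and nonincreasing, and it tends to zero at infinity. So it equals
$\omega((s,\infty))$ for a nonnegative measure $\omega$ on $(0,\infty)$. By \eqref{FH} and Fubini's theorem,
$G_N(X)=\int F_\lambda(X)\,d\omega(\lambda)$ for $X\in\SSS$. By Lemma \ref{level}, $\sum F_\lambda(D_hz)\geq0$ for
every $\lambda>0$.
\end{proof}

For $N(s)=s^q$ the measure in this proof is $\delta\lambda^{-1-\delta}d\lambda$ with $\delta=m+1-q$, as in
\cite{AP}. The exponent $q_m$ enters through the following computation.

\begin{lemma}\label{pointwise}
Let $\bar q\in(q_m,m+1]$. There are positive constants $\kappa,\ep,c,C$, depending only on $m$ and $\bar q$, such
that
$$G_N(X)\leq-c\,N(R(X))+C\,N(E(X))$$
for all $X\in\RR^2$ and all $N\in\NN(\bar q,\ep)$.
\end{lemma}

\begin{proof}
Let $G$ be the function obtained by putting $s^{\bar q}$ in place of $N(s)$, that is,
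$$G(X)=\frac{\kappa w\,\ell^{\bar q-m}}{\bar q-m}-\frac{mu\,\ell^{\bar q-1}}{\bar q-1}
-\frac{(m+1)\kappa\,\ell^{\bar q}}{\bar q},\qquad\ell=\ell(X).$$
It is continuous, and $G(\rho\circ X)=\rho^{\bar q}G(X)$. The graph of $\beta$ consists of the origin and the
dilates of $(1,1)$ and $(-\kappa,-\kappa^m)$. At both points $\ell=1$, and
\begin{align*}
G(1,1)&=\frac{m(m+1-\bar q)\kappa}{\bar q(\bar q-m)}-\frac{m}{\bar q-1},\\
G(-\kappa,-\kappa^m)&=\frac{(m+1-\bar q)\kappa}{\bar q(\bar q-1)}-\frac{\kappa^{m+1}}{\bar q-m}.
\end{align*}
If $\bar q=m+1$, both values are negative for every $\kappa$. If $\bar q<m+1$, both are negative exactly when
$\kappa_-(\bar q)<\kappa<\kappa_+(\bar q)$, where
\begin{equation}\label{kappas}
\kappa_+(q)=\frac{q(q-m)}{(m+1-q)(q-1)},\qquad\kappa_-(q)^m=\frac{(m+1-q)(q-m)}{q(q-1)}.
\end{equation}
Now $(\kappa_+(q)/\kappa_-(q))^m=\Xi(q)$. As $\bar q>q_m$, we can fix $\kappa$ so that $G<0$ on
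$\{E=0\}\setminus\{0\}$. By compactness there are $c>0$ and $\theta\in(0,1)$ such that $G\leq-2c$ on
$\{R=1,\ E\leq\theta\}$.

Let $X\neq0$, and write $X=\rho\circ X'$ with $\rho=R(X)$ and $R(X')=1$. Put $N_\rho(s)=N(\rho s)/N(\rho)$.
A change of variables gives
$$G_N(X)=N(\rho)\,G_{N_\rho}(X'),\qquad N(E(X))=N(\rho)\,N_\rho(E(X')).$$
By \eqref{Nprop}, $N_\rho(s)$ lies between $s^{\bar q-\ep}$ and $s^{\bar q+\ep}$. Also
$\ell(X')\leq\ell_0:=\max\{1,1/\kappa\}$, and $|H(s,X')|\leq C$ for $s\leq\ell_0$. Therefore
$$|G_{N_\rho}(X')-G(X')|\leq C\int_0^{\ell_0}|s^{\bar q-\ep}-s^{\bar q+\ep}|\,s^{-m-1}\,ds\leq c$$
once $\ep$ is small enough. If $E(X')\leq\theta$, this gives $G_{N_\rho}(X')\leq-c$. If $E(X')>\theta$, then
$G_{N_\rho}(X')\leq C$ while $N_\rho(E(X'))\geq\theta^{m+1}$. In both cases
$G_{N_\rho}(X')\leq-c+C\,N_\rho(E(X'))$. Multiplying by $N(\rho)$ completes the proof.
\end{proof}

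\section{Global estimates below the natural exponent}\label{sec3}

In this section $\bar q\in(q_m,m+1]$, the number $\ep$ is that of Lemma \ref{pointwise}, and
$N\in\NN(\bar q,\ep)$. Constants depend only on $m$ and $\bar q$ unless another dependence is shown. In
particular, they do not depend on $L$ or on the grid. Lemmas \ref{integrated} and \ref{pointwise} give
\begin{equation}\label{onesided}
\sum N(R(D_hz))\leq C\sum N(E(D_hz))\quad\text{if }D_hz\in\SSS\text{ everywhere}.
\end{equation}
We remove the restriction on $z$ by a comparison argument.

\begin{proposition}\label{twosided}
The inequality in \eqref{onesided} holds for every grid function $z$, with a larger constant $C$.
\end{proposition}

\begin{proof}
Let $D_hz=(u,w)$ and $f=w-\beta(u)$. There is a grid function $y$ such that $D_hy=(U,W)$ satisfies
\begin{equation}\label{aux}
W=\beta(U)+f^+.
\end{equation}
Indeed, given $y^{k-1}$, take for $y^k$ a minimizer of the coercive convex function
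$$g\mapsto\frac12\langle g,g\rangle+\frac{mh}{m+1}\sum_{x\in V}
\Big|\frac{g(x)-y^{k-1}(x)}{h}-(f^k(x))^+\Big|^{\frac{m+1}{m}}.$$
Its Euler--Lagrange equation is $U=\beta^{-1}(W-f^+)$.

By \eqref{aux}, $U>0$ implies $W>0$. So $D_hy\in\SSS$. Since $E(D_hy)\leq E(D_hz)$, estimate \eqref{onesided} yields
\begin{equation}\label{ybound}
\sum N(R(D_hy))\leq C\sum N(E(D_hz)).
\end{equation}
Next, we have
$$W-w=\beta(U)-\beta(u)+f^-.$$
Thus $U-u>0$ implies $W-w>0$, and $D_h(y-z)\in\SSS$ as well. By \eqref{elem2} with $X=-D_hz$ and $Y=D_hy$,
$$E(D_h(y-z))\leq E(D_hz)+\theta R(D_hz)+C(m,\theta)R(D_hy),\qquad0<\theta<1.$$
We apply \eqref{onesided} to $y-z$, and use \eqref{ybound} and $N(\theta s)\leq\theta N(s)$. This gives
$$\sum N(R(D_h(y-z)))\leq C\theta\sum N(R(D_hz))+C(\theta)\sum N(E(D_hz)).$$
Since $R(D_hz)\leq R(D_hy)+R(D_h(y-z))$, another use of \eqref{ybound} shows that $\sum N(R(D_hz))$ obeys a bound
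of the same form. All sums are finite, so the first term on the right can be absorbed when $\theta$ is small.
\end{proof}

\begin{theorem}\label{global}
Let $N\in\NN(\bar q,\ep)$ be given by \eqref{Nclass}. Suppose that $\phi\in L^1(\RR^{n+1})$ has compact support,
$\Delta\phi\in L^q$ and $\pa_t\phi\in L^{q/m}$. Then
\begin{equation}\label{modular}
\int N(R(D\phi))\,dx\,dt\leq C(m,\bar q)\int N(E(D\phi))\,dx\,dt.
\end{equation}
\end{theorem}

\begin{proof}
Assume first that $\phi$ is smooth. After a translation, its support lies in a cube $(0,T)^{n+1}$, and we extend
$\phi$ periodically in $x$. Put $h=T/J$ and $z^k(x)=\phi(x,kh)$. As $J\to\infty$, the difference
$D_hz^k(x)-D\phi(x,kh)$ tends to zero uniformly. Multiplying the inequality of Proposition \ref{twosided} by
$h^{n+1}$ and passing to the limit in the Riemann sums, we obtain \eqref{modular}.

In general, let $\phi_j$ be mollifications of $\phi$. Along a subsequence, $D\phi_j\to D\phi$ a.e., and the functions
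$R(D\phi_j)$ have a common majorant in $L^q$. Since $E\leq R$ and $N(s)\leq L^{r-q}s^q$, dominated convergence
gives \eqref{modular}.
\end{proof}

Part (i) of Theorem \ref{CZ} is the case $q=r=\bar q$ of Theorem \ref{global}.

\section{Interior estimates}\label{sec4}

We now prove part (ii) of Theorem \ref{CZ}. Let $u$ and $f$ be as in that statement, and put $w=\beta(u)+f$.
Then $w\in L^{q/m}_{\loc}(\OO)$ and $\pa_tu=\Delta w$.

\begin{lemma}\label{potential}
Let $B\subset\RR^n$ be a ball and $I$ an interval with $B\times I\Subset\OO$. Suppose that $u\in L^p(B\times I)$ for
some $p>1$. There is a function $\phi\in L^1(B\times I)$ with $D\phi=(u,w)$ such that
$$|\phi|+|\nabla\phi|\in L^{p_1}(B'\times I),\qquad p_1=\frac{n+2}{n+1}\,p,$$
for every ball $B'\Subset B$.
\end{lemma}

\begin{proof}
Fix $\chi\in C_0^\infty(I)$ with $\int\chi=1$. Let $\phi_0$ be the Newtonian potential with
$\Delta\phi_0=\int\chi(s)u(\cdot,s)\,ds$ in $B$, and set
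$$\phi(x,t)=\phi_0(x)+\int_I\chi(s)\int_s^tw(x,\tau)\,d\tau\,ds.$$
Then $\pa_t\phi=w$, $\phi\in L^\infty(I;L^1(B))$ and $\int\chi(t)\phi(\cdot,t)\,dt=\phi_0$. The distribution
$\Delta\phi-u$ is independent of $t$ and has zero average against $\chi$, so it vanishes. Interior estimates for
the Laplacian give $\phi\in L^p(I;W^{2,p}(B'))$. It remains to integrate in time the Gagliardo--Nirenberg
inequality
$$\|g\|_{W^{1,p_1}(B')}^{p_1}\leq C\,\|g\|_{W^{2,p}(B')}^{p}\,\|g\|_{L^1(B')}^{p_1-p}$$
with $g=\phi(\cdot,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CZ}{\rm(ii)}]
Let
$$\bar q=\sup\{p\leq r:\ u\in L^p_{\loc}(\OO)\}\in(q_m,m+1],$$
and let $\ep$ be given by Lemma \ref{pointwise}. Choose $p\in(\bar q-\ep,\bar q)$ so that
$p_1=\frac{n+2}{n+1}p>\bar q$, and put
$$\bar r=\min\{\bar q+\ep,\ p_1,\ r\}.$$
We claim that $u\in L^{\bar r}_{\loc}(\OO)$. Granting this, $\bar r\leq\bar q$ by the definition of $\bar q$. That
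forces $\bar r=r$, and the theorem follows.

To prove the claim, fix a point of $\OO$ and let $K_\rho$ be the ball in $\RR^{n+1}$ of radius $\rho$ about it.
Since $u\in L^p_{\loc}(\OO)$, Lemma \ref{potential} provides $\rho_0\leq1$ and a potential $\phi$ near
$\overline{K_{\rho_0}}$ such that
$$g:=1+|\phi|+|\nabla\phi|+|f|^{1/m}\in L^{\bar r}(K_{\rho_0}).$$
Let $N(s)=s^p\min\{s,L\}^{\bar r-p}$, so that $N\in\NN(\bar q,\ep)$ and $N(s)\leq s^{\bar r}$.

Given $\rho_0/2\leq\rho<\rho'\leq\rho_0$, take $\eta\in C_0^\infty(K_{\rho'})$ with $0\leq\eta\leq1$, $\eta=1$ on
$K_\rho$, and $|\pa_t\eta|+|\nabla\eta|+|\Delta\eta|\leq C(\rho'-\rho)^{-2}$. Then
$$D(\eta\phi)=\eta\,(u,w)+\big(2\nabla\eta\cdot\nabla\phi+\phi\Delta\eta,\ \phi\,\pa_t\eta\big),$$
so Theorem \ref{global} applies to $\eta\phi$. On $K_\rho$ we have $R(D(\eta\phi))\geq|u|$ and
$E(D(\eta\phi))=|f|^{1/m}\leq g$. On $K_{\rho'}\setminus K_\rho$ we have, by \eqref{elem1},
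$$E(D(\eta\phi))\leq R(D(\eta\phi))\leq2|u|+C(\rho'-\rho)^{-2}g.$$
Thus the function $\Psi(\rho)=\int_{K_\rho}N(|u|)$, which is finite because $u\in L^p_{\loc}$, satisfies
$$\Psi(\rho)\leq C_1\big(\Psi(\rho')-\Psi(\rho)\big)+C(\rho'-\rho)^{-2(m+1)}\int_{K_{\rho_0}}g^{\bar r}.$$
The constants do not depend on $L$. We add $C_1\Psi(\rho)$ to both sides, divide by $1+C_1$, and apply the
standard iteration lemma \cite[Lemma 6.1]{Giu}. The result is
$$\int_{K_{\rho_0/2}}|u|^p\min\{|u|,L\}^{\bar r-p}\leq C\rho_0^{-2(m+1)}\int_{K_{\rho_0}}g^{\bar r}.$$
Letting $L\to\infty$ proves the claim.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

We shall use two classical facts. Let $Q=B\times(t_0,t_1)$, where $B$ is a ball, and let $\bar u$ and $\bar w$ be
smooth on $\overline Q$.

\begin{itemize}
\item[(a)] There is a bounded weak solution $v$ of \eqref{pme} in $Q$ with initial value $\bar u(\cdot,t_0)$ such
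that $\beta(v)-\bar w\in L^2(t_0,t_1;W_0^{1,2}(B))$. It is obtained by uniformly parabolic regularization; see
\cite[Chapter 5]{Vaz}.
\item[(b)] For every compact $K\subset Q$, this solution satisfies
$$\|v\|_{C^\alpha(K)}+\|\nabla\beta(v)\|_{L^2(K)}\leq C,$$
where $\alpha>0$ and $C$ depend only on $n,m,K,Q$ and an upper bound for $\|v\|_{L^{m+1}(Q)}$.
\end{itemize}

In (b), the local bound for $|v|$ comes from Moser's iteration. Testing with $|v|^{s-2}v\eta^2$ raises the
integrability exponent from $s+m-1$ to $(1+2/n)s+m-1$, and one starts from $s=2$. The gradient bound is then the
energy estimate. For the H\"older estimate for bounded solutions of either sign, see \cite{Liao} and the earlier
work \cite{DF}.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $q<m+1$. Theorem \ref{CZ}(ii), with $f=0$ and $r=m+1$, gives $u\in L^{m+1}_{\loc}(\OO)$. The rest
of the proof is the usual energy argument.

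Fix $Q\Subset\OO$, and let $u_j$ and $w_j$ be the mollifications of $u$ and $\beta(u)$. Then $\pa_tu_j=\Delta w_j$.
Moreover, $u_j\to u$ in $L^{m+1}(Q)$, and $w_j-\beta(u_j)\to0$ in $L^{(m+1)/m}(Q)$. Let $v_j$ be the solution given by
(a) for the data $u_j,w_j$, and put
$$\zeta_j(\cdot,t)=\int_{t_0}^t\big(\beta(v_j)-w_j\big)\,ds\in W_0^{1,2}(B).$$
Then $\Delta\zeta_j=v_j-u_j$, and hence
$$\int_Q(v_j-u_j)(\beta(v_j)-w_j)=\int_Q\Delta\zeta_j\,\pa_t\zeta_j=-\frac12\int_B|\nabla\zeta_j(x,t_1)|^2\,dx\leq0.$$
With \eqref{elem3} this gives
$$2^{-m}\int_Q|v_j-u_j|^{m+1}\leq\int_Q(v_j-u_j)(w_j-\beta(u_j)).$$
By H\"older's inequality, $v_j\to u$ in $L^{m+1}(Q)$. The bounds in (b) are therefore uniform in $j$, and they
pass to $u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
Let $q_m<q<m+1$, and let $u$ be a solution with initial datum $u_0$. Extend it by $u=u_0$ for $t<0$. Put
$f=-\beta(u_0)$ for $t<0$ and $f=0$ for $t>0$. Then $\pa_tu=\Delta(\beta(u)+f)$ in $\TT^n\times(-\infty,T)$. By
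Theorem \ref{CZ}(ii), $u\in L^{m+1}(\TT^n\times(0,T'))$ for every $T'<T$.

If $\tilde u$ is a second solution, then $\zeta=\int_0^t(\beta(u)-\beta(\tilde u))\,ds$ satisfies
$\Delta\zeta=u-\tilde u$. Its mollifications $\zeta_j$ in the $x$ variable obey
$\int_0^{T'}\!\int_{\TT^n}\Delta\zeta_j\,\pa_t\zeta_j\leq0$. In the limit,
$$\int_0^{T'}\!\!\int_{\TT^n}(u-\tilde u)(\beta(u)-\beta(\tilde u))\leq0,$$
and so $u=\tilde u$. The second assertion follows from Theorem \ref{counter}, applied with $\OO$ compactly contained
in the product of a period cell with $(0,T)$.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{sec6}

Since the solution will have bounded support, we may assume that $m<q<q_m$. Let $Q=(0,1)^{n+1}$. A {\it parabolic
cube} is the image of $Q$ under a map $(x,t)\mapsto(x_0+\rho x,\,t_0+\rho^2t)$. The {\it copy} of
$\varphi\in C_0^\infty(Q)$ on such a cube is
$$\rho^2\varphi\big((x-x_0)/\rho,\ (t-t_0)/\rho^2\big).$$
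Copying does not change the distribution of the values of $D\varphi$ with respect to normalized Lebesgue measure.

We call a finitely supported probability measure $\nu$ on $\RR^2$ {\it attainable from} $X\in\RR^2$ if there are
$\varphi_j\in C_0^\infty(Q)$ such that the $D\varphi_j$ are uniformly bounded and
$$\int_Qg(X+D\varphi_j)\,dx\,dt\to\int g\,d\nu\quad\text{for every continuous }g.$$

\begin{lemma}\label{split}
Let $\nu$ be attainable from $X$, and let $Y$ be an atom of $\nu$ of mass $\alpha$. Suppose that
$Y=(1-\theta)Y_1+\theta Y_2$, where $0<\theta<1$ and $Y_1-Y_2$ is parallel to a coordinate axis. Then
$\nu+\alpha\big((1-\theta)\delta_{Y_1}+\theta\delta_{Y_2}-\delta_Y\big)$ is attainable from $X$.
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty(Q)$, $0\leq\chi\leq1$, and let $g$ be a smooth periodic function on $\RR$. As $j\to\infty$,
\begin{align*}
D\big(\chi\,j^{-2}g(jx_1)\big)&=\big(\chi\,g''(jx_1),\,0\big)+O(1/j),\\
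D\big(\chi\,j^{-1}g(jt)\big)&=\big(0,\,\chi\,g'(jt)\big)+O(1/j).
\end{align*}
Let $\chi$ tend to $1$ a.e. Let $g''$, respectively $g'$, tend boundedly a.e. to a periodic function of mean zero
with the two required values. A diagonal argument shows that $\nu'=(1-\theta)\delta_{Y_1}+\theta\delta_{Y_2}$ is
attainable from $Y$.

Let $\varphi_j$ and $\varphi_j'$ be sequences for $\nu$ and $\nu'$. For small $\tau>0$, the measure of the open set
$\{|X+D\varphi_j-Y|<\tau\}$ tends to $\alpha$. Fill this set, up to measure $1/j$, with finitely many disjoint
parabolic cubes, and add to $\varphi_j$ the copy of $\varphi_j'$ on each of them. On these cubes the new value of
$X+D\varphi_j$ differs by less than $\tau$ from the corresponding value of $Y+D\varphi_j'$. We let $j\to\infty$,
then $\tau\to0$, and take a diagonal sequence.
\end{proof}

\begin{lemma}\label{stair}
There is $C_0=C_0(m,q)$ with the following property. For every $X\in\RR^2$ and $\delta>0$ there is
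$\varphi\in C_0^\infty(Q)$ such that
\begin{equation}\label{stairineq}
\int_QE(X+D\varphi)^q<\delta,\qquad\int_QR(D\varphi)^q<C_0E(X)R(X)^{q-1}+\delta.
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=\kappa_+(q_m)=\kappa_-(q_m)$, in the notation \eqref{kappas}. A direct computation gives
$$\frac{\kappa}{1+\kappa}=\frac{q_m(q_m-m)}{2q_m-m-1},\qquad\frac{m}{1+\kappa^m}=\frac{q_m(q_m-1)}{2q_m-m-1}.$$
These two numbers add up to $q_m$. Hence the function
$$\vartheta(\sigma)=\frac{1+\kappa}{1+\kappa\sigma}\cdot\frac{1+(\kappa\sigma)^m}{\sigma^m(1+\kappa^m)}$$
satisfies $\vartheta(1)=1$ and $\vartheta'(1)=-q_m$. As $q<q_m$, we can fix $\sigma>1$ such that
$\vartheta\sigma^q<1$, where $\vartheta=\vartheta(\sigma)$.

Let $X=(u,w)$. If $E(X)=0$, take $\varphi=0$. Otherwise we may assume by symmetry that $w>\beta(u)$. Put
$$\lambda_0=2\max\{1,1/\kappa\}R(X),\qquad\lambda_i=\sigma^i\lambda_0,\qquad P_i=(-\kappa\lambda_i,\lambda_i^m).$$
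Starting from $\delta_X$, we perform the following splittings. Each is allowed by Lemma \ref{split}.

First split $X$ into the points $(\beta^{-1}(w),w)$ and $(-\kappa\lambda_0,w)$. The former lies on the graph of
$\beta$. By \eqref{elem3}, $0<\beta^{-1}(w)-u\leq2E(X)$, so the latter receives the mass
$$\theta_0=\frac{\beta^{-1}(w)-u}{\beta^{-1}(w)+\kappa\lambda_0}\leq\frac{2E(X)}{R(X)}.$$
Split it into $(-\kappa\lambda_0,-(\kappa\lambda_0)^m)$, which lies on the graph, and $P_0$.

Next, for $i=0,1,\dots$, split $P_i$ into the graph point $(\lambda_i,\lambda_i^m)$ and the point
$(-\kappa\lambda_{i+1},\lambda_i^m)$. Then split this last point into the graph point
$(-\kappa\lambda_{i+1},-(\kappa\lambda_{i+1})^m)$ and $P_{i+1}$. The fractions of mass that stay off the graph in
these two steps are the two factors of $\vartheta$.

After $i$ rounds we have a measure $\nu_i$, attainable from $X$, whose only atom off the graph is $P_i$. This atom
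has mass at most $\theta_0\vartheta^i$. Therefore
$$\int E^q\,d\nu_i\leq C\theta_0\lambda_0^q(\vartheta\sigma^q)^i\to0\quad\text{as }i\to\infty.$$
Since $E\leq R$, we also have
$$\int R(Y-X)^q\,d\nu_i(Y)\leq(2E(X))^q+C\theta_0\lambda_0^q\sum_{k\geq0}(\vartheta\sigma^q)^k
\leq C_0E(X)R(X)^{q-1}.$$
Taking $i$ large and using the definition of attainability, we obtain \eqref{stairineq}.
\end{proof}

\begin{lemma}\label{step}
For every $\phi\in C_0^\infty(\OO)$ and $\delta>0$ there is $\varphi\in C_0^\infty(\OO)$ such that
$\|\varphi\|_\infty\leq\delta$,
$$\int E(D\phi+D\varphi)^q\leq\delta,\qquad\int R(D\varphi)^q\leq C_0\int E(D\phi)R(D\phi)^{q-1}+\delta.$$
\end{lemma}

\begin{proof}
For each $X$ in the compact range of $D\phi$, take $\varphi_X$ from Lemma \ref{stair}, with $\delta/|\OO|$ in place
of $\delta$. The inequalities \eqref{stairineq} are strict. So there is $\tau_X>0$ such that they persist when $X$
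is replaced by any measurable function on $Q$ with values within $2\tau_X$ of $X$, the right side of the second one
being integrated over $Q$. Finitely many of the discs with center $X$ and radius $\tau_X$ cover the range of $D\phi$.

Take a grid of parabolic cubes of small size $\rho$. Those that meet the support of $\phi$ lie in $\OO$. On each of
them, $D\phi$ stays within $2\tau_X$ of one of the finitely many points $X$, and there we let $\varphi$ be the copy
of $\varphi_X$. Elsewhere we put $\varphi=0$. Summing over the cubes gives the two integral bounds. Finally,
$\|\varphi\|_\infty\leq\rho^2\max_X\|\varphi_X\|_\infty\leq\delta$ when $\rho$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Fix $\phi_0\in C_0^\infty(\OO)$ with $\|\phi_0\|_\infty=1$, and let $\delta_j=2^{-jq^2-2}$. Define
$\phi_{j+1}=\phi_j+\varphi_j$, where $\varphi_j$ is given by Lemma \ref{step} for $\phi_j$ and $\delta_j$. Put
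$$e_j=\|E(D\phi_j)\|_{L^q},\qquad M_j=\|R(D\phi_j)\|_{L^q}.$$
Then $e_{j+1}\leq2^{-jq}$. By H\"older's inequality, for $j\geq1$,
\begin{equation}\label{increment}
\|R(D\varphi_j)\|_{L^q}\leq\big(C_0e_jM_j^{q-1}+\delta_j\big)^{1/q}\leq C\,2^{-j}(1+M_j).
\end{equation}
By \eqref{elem1}, $1+M_{j+1}\leq(1+C2^{-j})(1+M_j)$, so the sequence $M_j$ is bounded. Hence the left sides of
\eqref{increment} are summable.

It follows that $\phi_j$ converges uniformly to a function $\phi$, that $\Delta\phi_j\to\Delta\phi$ in $L^q$, and
that $\pa_t\phi_j\to\pa_t\phi$ in $L^{q/m}$. As $e_j\to0$, we have $\pa_t\phi=\beta(\Delta\phi)$ a.e. Thus
$u=\Delta\phi$ is a very weak solution of \eqref{pme} in $\RR^{n+1}$. It belongs to $L^q$ and vanishes a.e. outside
$\OO$. Moreover, $\phi\not\equiv0$, because $\|\phi-\phi_0\|_\infty\leq\sum_j\delta_j\leq1/2$.

Suppose that $u\in L^p$ for some $p>q_m$. We may assume that $p<m+1$. Then $\pa_t\phi=\beta(u)\in L^{p/m}$, and
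Theorem \ref{CZ}(i) gives $\pa_t\phi=0$. Since $\phi$ has compact support, $\phi\equiv0$. This contradiction
completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} K. Adimurthi and N. C. Phuc, {\it Global Lorentz and Lorentz-Morrey estimates below the natural
exponent for quasilinear equations}, Calc. Var. Partial Differential Equations {\bf 54} (2015), 3107--3139.

\bibitem{BHV} F. Bernis, J. Hulshof, and J. L. V\'azquez, {\it A very singular solution for the dual porous medium
equation and the asymptotic behaviour of general solutions}, J. Reine Angew. Math. {\bf 435} (1993), 1--31.

\bibitem{BC} H. Brezis and M. G. Crandall, {\it Uniqueness of solutions of the initial-value problem for
$u_t-\Delta\varphi(u)=0$}, J. Math. Pures Appl. (9) {\bf 58} (1979), 153--163.

\bibitem{CT} M. Colombo and R. Tione, {\it Non-classical solutions of the $p$-Laplace equation}, arXiv:2201.07484.

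\bibitem{DK} B. E. J. Dahlberg and C. E. Kenig, {\it Weak solutions of the porous medium equation},
Trans. Amer. Math. Soc. {\bf 336} (1993), 711--725.

\bibitem{DaK} P. Daskalopoulos and C. E. Kenig, {\it Degenerate diffusions}, EMS Tracts in Mathematics {\bf 1},
European Mathematical Society, Z\"urich, 2007.

\bibitem{DF} E. DiBenedetto and A. Friedman, {\it H\"older estimates for nonlinear degenerate parabolic systems},
J. Reine Angew. Math. {\bf 357} (1985), 1--22.

\bibitem{Far} D. Faraco, {\it Milton's conjecture on the regularity of solutions to isotropic equations},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 20} (2003), 889--909.

\bibitem{Giu} E. Giusti, {\it Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{IS} T. Iwaniec and C. Sbordone, {\it Weak minima of variational integrals}, J. Reine Angew. Math.
{\bf 454} (1994), 143--161.

\bibitem{KL} J. Kinnunen and J. L. Lewis, {\it Very weak solutions of parabolic systems of $p$-Laplacian type},
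Ark. Mat. {\bf 40} (2002), 105--132.

\bibitem{KMSX} B. Kleiner, S. M\"uller, L. Sz\'ekelyhidi Jr., and X. Xie, {\it Rigidity of Euclidean product
structure: breakdown for low Sobolev exponents}, Commun. Pure Appl. Anal. {\bf 23} (2024).

\bibitem{Lew} J. L. Lewis, {\it On very weak solutions of certain elliptic systems}, Comm. Partial Differential
Equations {\bf 18} (1993), 1515--1537.

\bibitem{Liao} N. Liao, {\it A unified approach to the H\"older regularity of solutions to degenerate and singular
parabolic equations}, J. Differential Equations {\bf 268} (2020), 5704--5750.

\bibitem{Ose} A. Os\c{e}kowski, {\it Sharp martingale and semimartingale inequalities}, Monografie Matematyczne
{\bf 72}, Birkh\"auser, Basel, 2012.

\bibitem{Pie} M. Pierre, {\it Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure},
Nonlinear Anal. {\bf 6} (1982), 175--187.

\bibitem{SS} S. Schiffer and A. Sharif, {\it Very weak solutions of nonlinear elliptic systems with Orlicz growth},
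arXiv:2611.27385.

\bibitem{Sve} V. \v{S}ver\'ak, {\it New examples of quasiconvex functions}, Arch. Rational Mech. Anal. {\bf 119}
(1992), 293--300.

\bibitem{Tso} K. Tso, {\it On an Aleksandrov-Bakel'man type maximum principle for second-order parabolic equations},
Comm. Partial Differential Equations {\bf 10} (1985), 543--553.

\bibitem{Vaz} J. L. V\'azquez, {\it The porous medium equation. Mathematical theory}, Oxford University Press,
Oxford, 2007.

\end{thebibliography}
\end{document}
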